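\documentclass{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{geometry}

\title[Extensions of $\mathcal{Z}$-stable C*-algebras]{Classifying extensions of $\mathcal{Z}$-stable C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{para}[thm]{}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Z}{\mathcal{Z}}
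\newcommand{\M}{\mathbb{M}}
\newcommand{\Mul}{\mathcal{M}}
\newcommand{\ee}{\mathbf{Ext}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ind}{\mathrm{ind}}

\numberwithin{equation}{thm}

\begin{document}

\begin{abstract}
We classify, up to unitary equivalence, all extensions
$$0 \rightarrow \B \rightarrow \E \rightarrow \A \rightarrow 0$$
in which $\A$ is separable and nuclear and $\B$ is $\sigma$-unital and $\Z$-stable. The ideal need not be simple, its corona algebra need not be infinite, and the extension need not be full or have large complement. The invariants are the quasitraces of the corona algebra, a class in an ideal related KK group built from their kernels, and an index. No universal coefficient theorem is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Brown, Douglas and Fillmore showed that an essential unital extension of the compact operators by $C(Y)$, for $Y$ a compact planar set, is determined by Fredholm indices (\cite{BDF}). Kasparov's $KK^1$ carries their theory over to the absorbing extensions of a stable C*-algebra $\B$ (\cite{Kasparov}). Absorbing extensions are full, so this leaves out a great deal when the corona algebra $\C(\B)$ has many ideals, and it does not apply when $\B$ is not stable.

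Much of the later progress has rested on pure infiniteness. Lin determined which simple C*-algebras have a simple purely infinite corona algebra (\cite{Lin}), and Gabe, Lin and Ng classified their essential extensions (\cite{GLN}). For $\B$ simple, separable and $\Z$-stable, Ng and Wang (\cite{NW1}) classified the essential extensions with large complement in two more cases: full extensions when $\C(\B)$ is properly infinite, and arbitrary ones when $\C(\B)$ is purely infinite. The most general result that we know of is their later \cite{NW2} Theorem 3.7. It classifies the strongly $O_\infty$-stable essential extensions with large complement whenever $\C(\B)$ is properly infinite and $K_1$-injective.

In all these results, the quasitraces of $\C(\B)$ take only the values $0$ and $\infty$ on the range of the extension. This is a real restriction. If $\B$ is the stabilization of a simple unital AF algebra with infinitely many extreme traces, then $\C(\B)$ is not purely infinite (\cite{KNZ}), and there are extensions of $\B$, even by $\mathbb{C}$, to which none of the results applies (see \cite{NW2} Section 2).

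Here we keep $\Z$-stability of $\B$ and drop simplicity, the infiniteness hypotheses, fullness and the large complement. The first invariant of an extension $\sigma : \A \rightarrow \C(\B)$ is the family of traces $\tau \circ \sigma^+$ on the unitization of $\A$, where $\tau$ runs over all lower semicontinuous quasitraces of $\C(\B)$. We determine the set $\ee_\sigma(\A,\B)$ of unitary equivalence classes which share this invariant with $\sigma$. For this we let $X = Prim(\A)$ act on $\C(\B)$ by sending an ideal $\I$ of $\A$ to the common kernel of those $\tau$ for which $\tau \circ \sigma$ is densely finite on $\I$. Write $\C(\B)_\sigma$ for the resulting $X$-C*-algebra. If $\sigma$ is not unital in any nonzero quotient of $\C(\B)$, we obtain a canonical bijection
$$\ee_\sigma(\A,\B) \rightarrow KK(X; \A, \C(\B)_\sigma)$$
onto Kirchberg's ideal related KK group (Theorem \ref{thm:NowhereUnital}). For an arbitrary $\sigma$, the answer has two explicit corrections, in $K_0(\C(\B))$ and $K_1(\C(\B))$, which come from the unit (Theorem \ref{thm:Main}). The $\Z$-stable classification theorems of \cite{NW1} and \cite{NW2} are the traceless case (Corollary \ref{cor:PI}).

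The plan is to compare two extensions tracially and then measure what is left by KK theory. This is the trace-kernel method, developed for full maps in \cite{Schafhauser} and \cite{CGSTW}. What we add is a version for maps that are not full, in which each ideal of $\A$ has its own trace kernel. The main steps are Propositions \ref{prop:Tracial} and \ref{prop:Embed}. The first uses central averaging in the spirit of \cite{CETWW}. The second uses excision of pure states, as do \cite{KR} and the work of Matui and Sato on property (SI) (\cite{MS}). As in \cite{GLN} and \cite{NW1}, a result of Phillips and Weaver turns asymptotic statements into exact ones. The cone of all lower semicontinuous traces has also recently been shown to classify separable nuclear C*-algebras, with arbitrary ideal structure, after tensoring with the stabilized Razak--Jacelon algebra (\cite{TraceCone}); we do not use that result.

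\section{Some preliminaries}

\begin{para}
Throughout, $\A$ is a separable nuclear C*-algebra, $\B$ is a nonunital $\sigma$-unital $\Z$-stable C*-algebra, and $\pi : \Mul(\B) \rightarrow \D$ is the quotient map onto
$$\D =_{df} \C(\B) = \Mul(\B)/\B.$$
An \emph{extension} is a *-homomorphism $\phi : \A \rightarrow \D$ (its Busby invariant). We write $\phi^+$ for its unital extension to the forced unitization $\A^+$. Two extensions are \emph{weakly unitarily equivalent} if they are conjugate by a unitary of $\D$, and \emph{unitarily equivalent} if that unitary can be chosen to lift to a unitary of $\Mul(\B)$.

We write $\preceq$ for Cuntz subequivalence and $\oplus$ for the diagonal sum. As in \cite{NW1}, $\phi$ is \emph{full} if $Ideal(\phi(a)) = \D$ for all $a \neq 0$, is \emph{purely infinite} if $\phi(a) \oplus \phi(a) \preceq \phi(a)$ for all $a \geq 0$, and has \emph{large complement} if $1 \preceq p$ for a projection $p$ orthogonal to $\phi(\A)$.
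\end{para}

\begin{para}
We use three known facts about $\D$.
\begin{enumerate}
\item[(D1)] Every separable subset of $\D$ commutes with a unital copy of $\Z$ in $\D$ (\cite{FS} Theorem A). Hence $\M_n(\D)$, and the relative commutant of any separable C*-subalgebra of $\M_n(\D)$, are separably $\Z$-stable: each separable subset lies in a separable unital $\Z$-stable subalgebra. So is $\Mul(\B)$ (\cite{FS} Theorem B).
\item[(D2)] In a unital $\Z$-stable C*-algebra, full projections with the same $K_0$ class are equivalent, and the map $U/U_0 \rightarrow K_1$ is bijective (\cite{Jiang}). By passing to separable subalgebras, this holds for the algebras in (D1).
\item[(D3)] Let $\Q =_{df} C_b([1,\infty),\D)/C_0([1,\infty),\D)$, which contains $\D$ as the constant paths. For every separable unital C*-subalgebra $\mathcal{S} \subseteq \Q$, there is a unital *-homomorphism $\Psi : \mathcal{S} \rightarrow \D$ which fixes $\mathcal{S} \cap \D$ pointwise (\cite{PW} Proposition 1.4; see the proof of \cite{NW1} Lemma 3.7).
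\end{enumerate}
We call such a $\Psi$ a \emph{retraction}. Its domain is always taken to contain the separably many elements under discussion.
\end{para}

\begin{para}
By a \emph{quasitrace} we mean a lower semicontinuous $2$-quasitrace $\tau : (\D \otimes \K)_+ \rightarrow [0,\infty]$, not necessarily densely finite (see \cite{BK}, \cite{ERS}). These form a cone $QT(\D)$. Put $d_\tau(x) = \lim_n \tau(x^{1/n})$ and $\|x\|_\tau = \tau(x^*x)^{1/2}$. A quasitrace is monotone, is additive on commuting elements, and is a trace on every exact subalgebra (\cite{Haagerup}; \cite{BK} Remark 2.29). Also $\tau(x) = \int_0^\infty d_\tau((x-t)_+)\,dt$ for $x \geq 0$, and
$$\|x^*\|_\tau = \|x\|_\tau, \qquad \|yxz\|_\tau \leq \|y\|\|z\|\|x\|_\tau, \qquad \|x+y\|_\tau^2 \leq 4\|x\|_\tau^2 + 4\|y\|_\tau^2 .$$
The set $\N_\tau =_{df} \{x : \|x\|_\tau = 0\}$ is a closed ideal, and $\tau$ factors through the quotient by it. Every closed ideal is $\N_\tau$ for a $\tau$ with values in $\{0,\infty\}$. We also need the following.
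\begin{enumerate}
\item[(Q1)] $QT(\D)$ is compact for a topology in which $\tau_i \rightarrow \tau$ if and only if $\limsup \tau_i((x-\eta)_+) \leq \tau(x) \leq \liminf \tau_i(x)$ for all $x \geq 0$ and $\eta > 0$ (\cite{ERS} Theorem 4.4).
\item[(Q2)] If $0<c<1$ and $d_\tau(x) \leq c\, d_\tau(y)$ for all $\tau$, then $x \preceq y$. This follows from (D1), \cite{Rordam} Theorem 4.5 and \cite{ERS} Proposition 6.2.
\item[(Q3)] If a unital copy of $\Z$ commutes with $x \geq 0$, and $z \in \Z_+ - \{0\}$, then $\tau(xz) = \tau(x)\tr(z)$ and $d_\tau(xz) = d_\tau(x)d_{\tr}(z)$. Here $\tr$ is the unique tracial state of $\Z$.
\end{enumerate}
For (Q3), note that $C^*(x,\Z)$ is nuclear. So $z \mapsto \tau(xz)$ is a trace on $\Z$, and by simplicity it is either bounded or infinite at every nonzero positive element.

We write $h_\Z$ for an element of $\Z$ with spectrum $[0,1]$ whose distribution under $\tr$ is Lebesgue measure (\cite{Rordam} Theorem 2.1).
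\end{para}

\section{Classifying extensions: The tracial part}

We begin with the set to be computed and the action that computes it.

\begin{df} \label{df:Ext}
Let $\sigma : \A \rightarrow \D$ be an extension.
\begin{enumerate}
\item[(a)] $H_\sigma$ is the set of extensions $\phi$ with $\tau \circ \phi^+ = \tau \circ \sigma^+$ for all $\tau \in QT(\D)$, and $\ee_\sigma(\A,\B)$ is the set of their unitary equivalence classes.
\item[(b)] $\A_\tau$ is the closure of the ideal $\{a \in \A : \|\sigma(a)\|_\tau < \infty\}$. A bounded linear map $\rho : \A \rightarrow \D \otimes \K$ is \emph{negligible} if $\rho(\A_\tau) \subseteq \N_\tau$ for all $\tau \in QT(\D)$.
\item[(c)] Let $X = Prim(\A)$, and let $\A(U)$ be the ideal corresponding to an open set $U \subseteq X$. Then $\D_\sigma$ is $\D$ with the action of $X$ given by
$$\D_\sigma(U) =_{df} \D \cap \bigcap \{ \N_\tau : \A(U) \subseteq \A_\tau \}.$$
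\end{enumerate}
\end{df}

Thus a map $\A \rightarrow \D_\sigma$ is $X$-equivariant exactly when it is negligible. If $\phi \in H_\sigma$, then $Ideal(\phi^+(a)) = Ideal(\sigma^+(a))$ for all $a$. In particular, $\phi$ is essential, or unital, if and only if $\sigma$ is.

\begin{para} \label{para:Tests}
\emph{Until the end of Section \ref{sect:Unital}, $\A$ and $\sigma$ are unital, and $\phi, \psi \in H_\sigma$.}

Let $y$ run through a countable dense set of positive contractions of $\A$, and let $\epsilon$ run through $1/4, 1/5, \dots$. Let $f_j$ be $0$ on $[0,j\epsilon]$, $1$ on $[(j+1)\epsilon,1]$, and linear in between. Enumerate the triples $((y-3\epsilon)_+, f_2(y), f_1(y))$ as $(a_k,b_k,c_k)$, $k \geq 1$. Then $b_ka_k = a_k$ and $c_kb_k = b_k$.

If $y$ is within $\epsilon/2$ of $\A_\tau$, then $(y - 3\epsilon/4)_+$ is in the Pedersen ideal of $\A_\tau$, and so $d_\tau(\sigma(f_1(y))) < \infty$. Hence, for each $\tau$,
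\begin{equation} \label{equ:Dense}
\{ a_k : d_\tau(\sigma(c_k)) < \infty \} \text{ spans a dense subspace of } \A_\tau .
\end{equation}
Put
$$T_k =_{df} \{\tau \in QT(\D) : \tau(\sigma(b_k)) \leq 1\} \quad \text{and} \quad \|x\|_k =_{df} \sup_{\tau \in T_k} \|x\|_\tau .$$
The set $T_k$ is compact and convex. For $\tau \in T_k$ we have $d_\tau(\sigma(a_k)) \leq 1$, and so $a_k \in \A_\tau$.
\end{para}

\begin{lem} \label{lem:Retraction}
Suppose we are given finitely many bounded linear maps $\rho : \A \rightarrow \Q$, such that each $\rho(a_k)$ is represented by a path $\{x_t\}$ with $\|x_t\|_k \rightarrow 0$.

Then there is a retraction $\Psi$ for which all the maps $\Psi \circ \rho$ are negligible.
\end{lem}

\begin{proof}
Fix $\rho$, $k$, $n \geq 1$ and a rational $\eta > 0$. Put $y_t = x_t^*x_t$, and let $y \in \Q$ be the class of this path. By scaling, $\tau(y_t) \leq \|x_t\|_k^2\, \tau(\sigma(b_k))$ whenever both factors are finite. So for all large $t$,
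$$n\, d_\tau((y_t - \eta)_+) \leq \tfrac12\, d_\tau(\sigma(b_k)) \quad \text{for all } \tau \in QT(\D).$$
By (Q2), there is a row $r_t \in \sigma(b_k)^{1/2}\M_{1,n}(\D)$ with $\|r_t^*r_t - y_t \otimes 1_n\| < 2\eta$.

Choose large $t_1 < t_2 < \cdots$, tending to infinity, such that $y_t$ varies by less than $\eta$ on each $[t_i,t_{i+1}]$. Let $\{g_i\}$ be the piecewise linear partition of unity with these nodes. The two rows $\sum_{i \text{ even}} g_i(t)^{1/2} r_{t_i}$ and $\sum_{i \text{ odd}} g_i(t)^{1/2} r_{t_i}$ define $R \in \M_{2,n}(\Q)$ with
$$\sigma(c_k)R = R \quad \text{and} \quad \|R^*R - y \otimes 1_n\| \leq 3\eta.$$

Take a retraction $\Psi$ whose domain includes the entries of these countably many $R$. Then $(\Psi(y) - 4\eta)_+ \otimes 1_n \preceq \sigma(c_k) \otimes 1_2$ for all $n$ and $\eta$. So $\Psi(\rho(a_k)) \in \N_\tau$ whenever $d_\tau(\sigma(c_k)) < \infty$. Now apply (\ref{equ:Dense}).
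\end{proof}

\begin{para}
For $v \in \D$ and $a \in \A$, put
$$\Delta(v,a) =_{df} \big(v\phi(a) - \psi(a)v\big) \oplus (1-v^*v)\phi(a) \oplus (1-vv^*)\psi(a).$$
We call $v$ a \emph{tracial equivalence} from $\phi$ to $\psi$ if $\Delta(v,\cdot)$ is negligible. Adjoints and products of tracial equivalences are tracial equivalences. If $v$ is a contraction and $g \in \D$ commutes with $v$, then
\begin{equation} \label{equ:Crude}
\|\Delta(v,a)g\|_\tau^2 \leq 5\|\phi(a)g\|_\tau^2 + 5\|\psi(a)g\|_\tau^2 .
\end{equation}
\end{para}

To construct a tracial equivalence, we first deal with finitely many quasitraces.

\begin{lem} \label{lem:Local}
Let $\tau_k \in T_k$ for $1 \leq k \leq m$, and let $\epsilon > 0$.

Then there is a contraction $v \in \D$ with $\|\Delta(v,a_k)\|_{\tau_k} < 7\epsilon$ for $1 \leq k \leq m$.
\end{lem}

\begin{proof}
Put $\I_k = \A_{\tau_k}$, and let $q_k \in \A^{**}$ be the unit of $\I_k^{**}$. The restriction of $\tau_k \circ \sigma$ to $\I_k$ is a densely finite lower semicontinuous trace. So it extends to a normal semifinite trace $\lambda_k$ on $\A^{**}$ with $\lambda_k(1-q_k) = 0$. The trace $\lambda = \sum_k \lambda_k$ is again semifinite. Hence there is a projection $r \in \A^{**}$ with $\lambda(r) < \infty$ and $\|a_k - ra_kr\|_{\lambda_k} < \epsilon$ for all $k$.

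As $\A$ is nuclear, $r\A^{**}r$ is injective. By Connes' theorem (\cite{Connes}), there are a finite dimensional C*-algebra $\F \subseteq r\A^{**}r$ and $a_k' \in \F$ with $\|a_k - a_k'\|_{\lambda_k} < \epsilon$. Adjoining the central projections $rq_k$ to $\F$, we may assume that $a_k' = q_ka_k'$. Let $\{e^j_{il}\}$ be matrix units for the $j$th summand of $\F$, and put
$$S_j = \{k : e^j_{11} \leq q_k\}, \qquad \I^j = \bigcap_{k \in S_j} \I_k, \qquad \mu_j = \sum_{k \in S_j} \lambda_k .$$
Then $a_k'$ involves only summands with $k \in S_j$, and we discard those with $S_j = \emptyset$.

Let $\delta > 0$. Below, $o(1)$ refers to $\delta \rightarrow 0$ with $\F$ and the $a_k'$ fixed. The trace $\mu_j$ is densely finite on $\I^j$, and $e^j_{11} \in (\I^j)^{**}$ has finite trace. So there is a positive contraction $g_j \in \I^j$ with $\|g_j - e^j_{11}\|_{\mu_j} < \delta$. (Compress $e^j_{11}$ by an element of finite trace from an approximate unit of $\I^j$, and use Kaplansky's theorem.) By \cite{HKW} Lemma 1.1, the inclusion $\F \rightarrow \A^{**}$ is a pointwise strong* limit of completely positive contractive order zero maps $\gamma : \F \rightarrow \A$. Choose one with $\|(\gamma(e^j_{i1}) - e^j_{i1})g_j\|_{\mu_j} < \delta$ for all $i,j$, and put
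$$x^j_i = \gamma(e^j_{i1})g_j, \qquad h_j = g_j\gamma(e^j_{11})^2g_j .$$
These are contractions in $\I^j$, and
\begin{equation} \label{equ:Columns}
(x^j_i)^*x^{j'}_{i'} = \delta_{jj'}\delta_{ii'}h_j, \qquad \|x^j_i - e^j_{i1}\|_{\mu_j} < 2\delta, \qquad \|h_j - e^j_{11}\|_{\mu_j} < 4\delta .
\end{equation}

Fix continuous $f, f' : [0,1] \rightarrow [0,1]$, equal to $0$ near $0$ and to $1$ near $1$, with $f'f = f$. Then $|f'(t) - t| \leq C(t-t^2)$ and $f'(t) - f(t) \leq C(t-t^2)^2$ for some constant $C$. Since $\|h_j - h_j^2\|_{\mu_j} = o(1)$, both $\|f'(h_j) - h_j\|_{\mu_j}$ and $\mu_j(f'(h_j) - f(h_j))$ are $o(1)$.

Take a copy of $\Z$ commuting with $\phi(\A)$, and a positive contraction $z \in \Z$ with $d_{\tr}(z) < 1$. By (Q3) and (Q2), $\phi(f(h_j))z \preceq \psi(f(h_j))$. So for $\eta > 0$ there is $w_j \in \D$ with
$$w_j^*w_j = (\phi(f(h_j))z - \eta)_+ \quad \text{and} \quad \psi(f'(h_j))w_j = w_j = w_j\phi(f'(h_j)).$$
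Taking $\tr(z)$ close to $1$ and then $\eta$ small, we get $\tau_k(w_j^*w_j) > \lambda_k(f(h_j)) - \delta$ for $k \in S_j$. Then $\tau_k$ is $o(1)$ at the positive contractions $\phi(f'(h_j)) - w_j^*w_j$ and $\psi(f'(h_j)) - w_jw_j^*$. Fix $k \in S_j$, and write $x \approx x'$ if $\|x - x'\|_{\tau_k} = o(1)$. We have shown that
\begin{equation} \label{equ:w}
w_j^*w_j \approx \phi(h_j), \qquad w_jw_j^* \approx \psi(h_j), \qquad w_j\phi(h_j) \approx w_j \approx \psi(h_j)w_j .
\end{equation}

Let $v = \sum_{j,i} \psi(x^j_i)w_j\phi(x^j_i)^*$. The terms have orthogonal ranges and orthogonal supports, so $v$ is a contraction. Let $k \in S_j$ and $y = x^j_i(x^j_l)^*$. Because the orthogonality in (\ref{equ:Columns}) is exact, the other summands of $\F$ do not enter the following products, in which we omit $j$. By (\ref{equ:Columns}) and (\ref{equ:w}),
\begin{align*}
v\phi(y) &= \psi(x_i)w\phi(h)\phi(x_l)^* \approx \psi(x_i)\psi(h)w\phi(x_l)^* = \psi(y)v,\\
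v^*v\phi(y) &= \phi(x_i)w^*\psi(h)w\phi(h)\phi(x_l)^* \approx \phi(x_ihx_l^*) \approx \phi(y),
\end{align*}
and likewise $vv^*\psi(y) \approx \psi(y)$. So $\Delta(v,y) \approx 0$.

Let $a_k'' \in \I_k$ be obtained from $a_k'$ by replacing each $e^j_{il}$ with $x^j_i(x^j_l)^*$. Then $\Delta(v,a_k'') \approx 0$, and $\|\sigma(a_k - a_k'')\|_{\tau_k} < \epsilon$ for small $\delta$. By (\ref{equ:Crude}), $\|\Delta(v,a_k)\|_{\tau_k}^2 \leq 40\epsilon^2 + o(1)$.
\end{proof}

\begin{prop} \label{prop:Tracial}
There is a tracial equivalence from $\phi$ to $\psi$.
\end{prop}

\begin{proof}
We start with an averaging estimate. Let $V : [0,1] \rightarrow \D$ be a continuous path of contractions which takes constant values $v_j$ on finitely many disjoint open intervals, of lengths $\alpha_j$. Take a copy of $\Z$ commuting with $\phi(\A)$, $\psi(\A)$ and the range of $V$. Then $V(h_\Z)$ is a well-defined contraction in $\D$, and for all $k$ and $\tau \in T_k$,
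\begin{equation} \label{equ:Average}
\|\Delta(V(h_\Z),a_k)\|_\tau^2 \leq \sum_j \alpha_j \|\Delta(v_j,a_k)\|_\tau^2 + 10\Big(1 - \sum_j \alpha_j\Big).
\end{equation}
To see this, take continuous $0 \leq g_j \leq 1$ supported in the intervals, and let $g_0 = 1 - \sum_j g_j$. The element $Y = |\Delta(V(h_\Z),a_k)|^2$ is the sum of the commuting elements $Yg_j(h_\Z)$. For $j \neq 0$, we have $Yg_j(h_\Z) = |\Delta(v_j,a_k)|^2g_j(h_\Z)$, and (Q3) applies. By (\ref{equ:Crude}) and (Q3), $\tau(Yg_0(h_\Z)) \leq 10\int_0^1 g_0$. Letting the $g_j$ increase to the indicator functions gives (\ref{equ:Average}).

Fix $m$. For a contraction $v$, consider the affine function
$$\Phi_v(\tau_1,\dots,\tau_m) = \sum_{k=1}^m \|\Delta(v,a_k)\|_{\tau_k}^2$$
on $T = T_1 \times \dots \times T_m$. If $Y = |\Delta(v,a_k)|^2$ and $\tau \in T_k$, then $d_\tau(Y) \leq 4$, so $\tau(Y) \leq \tau((Y-\eta)_+) + 4\eta$. Thus $\Phi_v$ is finite and, by (Q1), continuous. By Lemma \ref{lem:Local} and compactness, there are contractions $v_1,\dots,v_n$ with $\min_j \Phi_{v_j} < 1/m$ on $T$. So the image of $T$ under $(\Phi_{v_j})_j$ is a compact convex set disjoint from $[1/m,\infty)^n$. Separating the two sets gives a probability vector $(\beta_j)$ with $\max_T \sum_j \beta_j\Phi_{v_j} < 1/m$. Apply (\ref{equ:Average}) with $\alpha_j = c\beta_j$, where $c<1$ is close to $1$. This gives a contraction $w_m$ with
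$$\|\Delta(w_m,a_k)\|_k^2 \leq 1/m \quad \text{for } k \leq m.$$

Now take a copy of $\Z$ commuting with $\phi(\A)$, $\psi(\A)$ and all the $w_m$. For $t \in [m,m+1]$, let $V_t = (1-g_{m,t})w_m + g_{m,t}w_{m+1}$. Here $t \mapsto g_{m,t}$ is a norm-continuous path of continuous functions $[0,1] \rightarrow [0,1]$, from $0$ to $1$, each of which takes only the values $0$ and $1$ off an interval of length at most $1/m$. The path $v_t = V_t(h_\Z)$ is norm-continuous. By (\ref{equ:Average}), $\|\Delta(v_t,a_k)\|_k^2 \leq 11/m$ for $k \leq m \leq t$. By Lemma \ref{lem:Retraction}, some retraction sends $\{v_t\}$ to a tracial equivalence.
\end{proof}

\begin{para} \label{para:Leibniz}
Put
\begin{align*}
E_\phi &=_{df} \{x \in \D : \phi(\cdot)x \text{ is negligible}\}, \qquad \HH_\phi =_{df} E_\phi \cap E_\phi^*,\\
\PP_\phi &=_{df} \{x \in \D : [x,\phi(\cdot)] \text{ is negligible}\}.
\end{align*}
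Then $E_\phi$ is a closed right ideal with $\phi(\A)E_\phi \subseteq E_\phi$, and $\HH_\phi$ is an ideal of the unital C*-algebra $\PP_\phi$.

Suppose that $v \in \D$ and that $\delta(a) = v\phi(a) - \psi(a)v$ is negligible. Then $vE_\phi \subseteq E_\psi$ and $v^*E_\psi \subseteq E_\phi$. Moreover, the identity $\delta(ab) = \delta(a)\phi(b) + \psi(a)\delta(b)$ shows that $\delta(\A) \subseteq E_\psi \cap E_\phi^*$.
\end{para}

\begin{prop} \label{prop:Connected}
\begin{enumerate}
\item If $u \in \PP_\phi$ is unitary modulo $\HH_\phi$, then there are self-adjoint $y,y' \in \PP_\phi$ with $u - e^{iy}e^{iy'} \in \HH_\phi$.
\item The set of tracial equivalences from $\phi$ to $\psi$ is path connected in norm.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take a copy of $\Z$ commuting with $u$ and $\phi(\A)$, and put $w = ue^{2\pi i h_\Z} \in \PP_\phi$. A bar denotes the image in $\PP_\phi/\HH_\phi$, which we may assume to be nonzero. Choose a bounded norm-continuous path $f_t \in C(\mathbb{T},\mathbb{R})$ with $e^{if_t(\zeta)} = \zeta$ off an arc of Haar measure $1/t$. Lift $f_t(\bar{w})$ to a bounded continuous path of self-adjoint elements $y_t \in \PP_\phi$.

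Let $\tau \in T_k$. Modulo $\N_\tau$, the element $x = \phi(a_k)^2$ commutes with $\PP_\phi$ and annihilates $\HH_\phi$. So multiplication gives a *-homomorphism from the nuclear C*-algebra $C^*(x) \otimes C^*(\bar{u}) \otimes \Z$ to the quotient of $\D$ by $\N_\tau$. Hence $\omega(\bar{b}) = \tau(x^{1/2}bx^{1/2})$, $b \geq 0$, defines a trace of norm at most $1$ on $C^*(\bar{u}) \otimes \Z$. As $\Z$ has a unique tracial state, $\omega(\bar{w}^n) = \omega(\bar{u}^n)\tr(e^{2\pi i n h_\Z}) = 0$ for $n \neq 0$. Thus the distribution of $\bar{w}$ is a multiple of Haar measure, and
$$\|(e^{iy_t} - w)\phi(a_k)\|_\tau^2 = \omega(|e^{if_t(\bar{w})} - \bar{w}|^2) \leq 4/t .$$
Also $\|[y_t,\phi(a_k)]\|_k = 0$. By Lemma \ref{lem:Retraction}, there is a self-adjoint $y \in \PP_\phi$ such that $(e^{iy} - w)\phi(\cdot)$ is negligible. So $e^{iy} - w \in \HH_\phi$, and we take $y' = -2\pi h_\Z$.

(2) Given tracial equivalences $v$ and $v'$, apply (1) to $u = v^*v'$. The elements $v_s = ve^{isy}e^{isy'}$, $s \in [0,1]$, are tracial equivalences, and $v_0 = v$. The maps $(v' - v_1)\phi(\cdot)$ and $\psi(\cdot)(v' - v_1)$ are negligible. So the line segment from $v_1$ to $v'$ also consists of tracial equivalences.
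\end{proof}

\section{Classifying extensions: The unital case} \label{sect:Unital}

A \emph{negligible module} is a countably generated Hilbert $\D$-module $F$, with a unital representation of $\A$, such that $a \mapsto \langle \xi, a\eta \rangle$ is negligible for all $\xi,\eta \in F$. In place of Voiculescu's theorem, we prove that every negligible module sits inside every $\phi \in H_\sigma$. This needs a lemma about $\A$ alone, whose proof adapts the separation argument of \cite{KR} Section 7.

\begin{para} \label{para:Frames}
Let $\epsilon > 0$, and let $\G \subset \A$ be a finite set of self-adjoint contractions with $1 \in \G$. A \emph{frame} consists of $r_1,\dots,r_n \in \A$, positive contractions $f, f' \in \A$ with $f'f = f$, and a unital completely positive map $\theta : \A \rightarrow \M_n$, such that
$$\big\| \big[ f'(r_i^*ar_j - \theta(a)_{ij})f' \big]_{i,j} \big\| < \epsilon \quad \text{for all } a \in \G.$$
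Suppose that $\A$ acts unitally on a Hilbert module, that $f'\eta_i = \eta_i$ for all $i$, and that $\eta = \sum_i r_i\eta_i$. Then for $a \in \G$,
\begin{equation} \label{equ:Frame}
\pm\Big( \langle \eta, a\eta \rangle - \sum_{i,j} \theta(a)_{ij}\langle \eta_i,\eta_j \rangle \Big) \leq \epsilon \sum_i \langle \eta_i,\eta_i \rangle .
\end{equation}
We call $x \in \A$ \emph{elementary} if $x \in \sum_i r_if\A$ for some frame.
\end{para}

\begin{lem} \label{lem:Excision}
There are finitely many elementary $x_l \in \A$ such that $\|a - \sum_l x_l^*ax_l\| < \epsilon$ for all $a \in \G$.
\end{lem}

\begin{proof}
Suppose not. By the Hahn--Banach theorem, there are $\ell_a \in \A^*$, $a \in \G$, with
$$\mathrm{Re} \sum_a \ell_a(a) < 0 \leq \mathrm{Re} \sum_a \ell_a(x^*ax) \quad \text{for all elementary } x.$$
The $\ell_a$ are linear combinations of positive functionals, all dominated by a single one. In its GNS representation $(\varrho,H,\xi)$, we have $\ell_a = \langle \xi, \varrho(\cdot)c_a\xi \rangle$ with $c_a \in \varrho(\A)'$. Put $Y = \mathrm{Re}\sum_a \varrho(a)c_a$. Then $Y$ is not positive. On the other hand, since $\xi$ is cyclic,
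\begin{equation} \label{equ:Positive}
\big[ \varrho(r_if)^* Y \varrho(r_jf) \big]_{i,j} \geq 0 \quad \text{for every frame.}
\end{equation}

Let $\E$ be the unital C*-algebra generated by the $c_a$. Choose an irreducible representation $\nu$ of $C^*(\varrho(\A),\E)$ such that $\nu(Y)$ is not positive, and put $\A_1 = \nu(\varrho(\A))$. Then $\A_1''$ is a factor, so multiplication is injective on the algebraic tensor product of $\A_1$ and $\nu(\E)$. By nuclearity, the range of $\nu$ is $\A_1 \otimes_{\min} \nu(\E)$. Also, $\A_1$ is separable and prime, hence primitive. So the GNS representation $(\varrho_\omega,H_\omega,\xi_\omega)$ of some pure state $\omega$ of $\A$ induces a faithful representation of $\A_1$.

Represent the range of $\nu$ faithfully on $H_\omega \otimes H'$, where $\nu(\E)$ acts faithfully on $H'$. There is a vector $\zeta = \sum_{i=1}^n \varrho_\omega(r_i)\xi_\omega \otimes \eta_i$, with the $\varrho_\omega(r_i)\xi_\omega$ orthonormal, for which $\langle \zeta, \nu(Y)\zeta \rangle < 0$. Put $\theta(a) = [\omega(r_i^*ar_j)]_{i,j}$. By \cite{AAP} Proposition 2.2, there is a net of positive contractions $e \in \A$ with $\omega(e) = 1$ and $\|e(b - \omega(b))e\| \rightarrow 0$ for all $b \in \A$. For $e$ far out in the net, $f' = \min(2e,1)$ and $f = (2e-1)_+$ complete a frame, and $\varrho_\omega(f)\xi_\omega = \xi_\omega$. Apply $\nu$ to (\ref{equ:Positive}) and evaluate at the vector $(\xi_\omega \otimes \eta_i)_i$. This gives $\langle \zeta, \nu(Y)\zeta \rangle \geq 0$, a contradiction.
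\end{proof}

For strongly $O_\infty$-stable extensions, the next result is close to the decomposition theorem in \cite{NW2} Section 2.

\begin{prop} \label{prop:Embed}
Let $G$ be a negligible module, and fix a unital copy of $\Z$ commuting with $\phi(\A)$.

Then there are an inner product preserving $\D$-module map $W : G \rightarrow \D$ and a nonzero positive contraction $z \in \Z$ such that $W(a\xi) = \phi(a)W(\xi)$ and $zW(\xi) = 0$ for all $a \in \A$ and $\xi \in G$.
\end{prop}

\begin{proof}
Let $\xi_1,\xi_2,\dots$ generate $G$, and let $z,z_1,z_2,\dots \in C^*(h_\Z)$ be pairwise orthogonal nonzero positive contractions. Fix $m$, and view $\xi = (\xi_1,\dots,\xi_m)$ as a vector in the Hilbert $\M_m(\D)$-module $G^m$. The map $\rho(a) = \langle \xi, a\xi \rangle$ is completely positive and negligible. Let $\G$ and $\epsilon < 1/2$ be as in \ref{para:Frames}. We claim that there is a row $\zeta \in (\overline{z_m\D})^m$ with
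\begin{equation} \label{equ:Dominate}
\|\zeta^*\phi(a)\zeta - \rho(a)\| \leq 7\epsilon\|\rho\| + \epsilon \quad \text{for all } a \in \G.
\end{equation}

Take $x_l = \sum_i r_{l,i}f_lc_{l,i}$ from Lemma \ref{lem:Excision}. Put $\eta_{l,i} = f_lc_{l,i}\xi$ and $Y_l = [\langle \eta_{l,i},\eta_{l,j} \rangle]_{i,j}$. Choose pairwise orthogonal nonzero positive elements $z_{m,l} \in \overline{z_m\Z z_m}$. If $d_\tau(\phi(f_l)z_{m,l}) < \infty$, then $f_l \in \A_\tau$ by (Q3), and so $Y_l \in \N_\tau$. By (Q2), $Y_l \preceq \phi(f_l)z_{m,l}$. Hence there are rows $\zeta_{l,i} \in (\phi(f_l)z_{m,l})^{1/2}\D^m$ with $[\zeta_{l,i}^*\zeta_{l,j}]_{i,j}$ as close to $Y_l$ as we like.

Put $\zeta_l = \sum_i \phi(r_{l,i})\zeta_{l,i}$ and $\zeta = \sum_l \zeta_l$. Since the $z_{m,l}$ are orthogonal, $\zeta^*\phi(a)\zeta = \sum_l \zeta_l^*\phi(a)\zeta_l$. Let $P = \sum_{l,i} \langle \eta_{l,i},\eta_{l,i} \rangle$. By (\ref{equ:Frame}) with $a = 1$, we have $(1-\epsilon)P \leq \rho(\sum_l x_l^*x_l)$, so $\|P\| \leq 3\|\rho\|$. Now apply (\ref{equ:Frame}) to the $\eta_{l,i}$ and to the $\zeta_{l,i}$, and sum over $l$. If the approximations to the $Y_l$ are close enough, then
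$$\Big\| \zeta^*\phi(a)\zeta - \rho\Big(\sum_l x_l^*ax_l\Big) \Big\| \leq 2\epsilon\|P\| + \epsilon \quad \text{for all } a \in \G.$$
This proves (\ref{equ:Dominate}).

So there are elements $\zeta_s(m) \in \overline{z_m\D}$, bounded in $m$ for each $s$, with $\zeta_s(m)^*\phi(a)\zeta_{s'}(m) \rightarrow \langle \xi_s, a\xi_{s'} \rangle$ for all $s$, $s'$ and $a \in \A$. Interpolate by
$$\zeta_s(m+t) = \sqrt{1-t}\,\zeta_s(m) + \sqrt{t}\,\zeta_s(m+1), \qquad t \in [0,1].$$
The cross terms vanish, so the same limits hold along these paths. Applying a retraction gives $\zeta_s \in \D$ with $\zeta_s^*\phi(a)\zeta_{s'} = \langle \xi_s, a\xi_{s'} \rangle$ and $z\zeta_s = 0$. The rule $a\xi_sd \mapsto \phi(a)\zeta_sd$ preserves inner products, and so extends to the required $W$.
\end{proof}

\begin{para} \label{para:KK}
We recall what we need about ideal related KK theory (\cite{Kirchberg}) from \cite{Gabe} Section 12; see also \cite{Szabo} Section 3. The group $KK(X;\A,\D_\sigma)$ consists of the homotopy classes of those countably generated Kasparov $\A$--$\D$ modules whose coefficient maps are negligible, the same being required at every point of a homotopy. Since $\A$ is unital, we can compress by its unit. So it is enough to consider \emph{cycles} $(F_0,F_1,v)$, where $F_0$ and $F_1$ are negligible modules, $v : F_0 \rightarrow F_1$ is adjointable, and the \emph{defects} $1-v^*v$, $1-vv^*$ and $va - av$ ($a \in \A$) are compact.
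\begin{enumerate}
\item[(K1)] Homotopy agrees with operator homotopy modulo degenerate modules. Thus, if $(F_0,F_1,v)$ has class zero, then for some negligible module $G$, there is a norm-continuous path of cycles on $(F_0 \oplus G, F_1 \oplus G)$ from $v \oplus 1$ to a unitary which intertwines the actions of $\A$.
\item[(K2)] Whether or not $\A$ is unital, the group also consists of the homotopy classes of \emph{Cuntz pairs}. These are pairs $(\theta_0,\theta_1)$ of possibly nonunital representations on $\ell^2(\D)$, with negligible coefficient maps, such that each $\theta_0(a) - \theta_1(a)$ is compact.
\end{enumerate}
For closed submodules $F_i \subseteq F_i'$, complemented or not, we regard $\K(F_i,F_j)$ as a subspace of $\K(F_i',F_j')$ in the usual isometric way. For closed right ideals of $\D$, this gives $\K(F_i,F_j) = F_j \cap F_i^*$.
\begin{enumerate}
\item[(K3)] Let $(F_0',F_1',v)$ be a cycle, and let $F_i \subseteq F_i'$ be countably generated submodules preserved by $\A$, $v$ and $v^*$. If the defects lie in the spaces $\K(F_i,F_j)$, then $(F_0,F_1,v)$ has the same class.
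\end{enumerate}
Indeed, the modules $\{\xi \in C([0,1],F_i') : \xi(0) \in F_i\}$ give a homotopy. This also works for nonunital representations and in ordinary KK theory.

Forgetting the action of $X$ and restricting to $\mathbb{C}1 \subseteq \A$ defines a homomorphism
$$\ind : KK(X;\A,\D_\sigma) \rightarrow KK(\mathbb{C},\D) = K_0(\D).$$
\end{para}

For a negligible module $F$, let $\PP(F)$ be the C*-algebra of adjointable operators which commute with $\A$ modulo $\K(F)$. The following is a form of an argument of Dadarlat and Eilers (\cite{DE}).

\begin{lem} \label{lem:DE}
Let $y \in \PP(F)$ be self-adjoint.

Then there is a bounded continuous path of self-adjoint $y_t \in \K(F)$ such that $e^{-iy_t}be^{iy_t} \rightarrow e^{-iy}be^{iy}$ in norm for all $b \in \A + \K(F)$.
\end{lem}

\begin{proof}
Let $y_t = e_tye_t$, where $\{e_t\}$ is a continuous approximate unit of $\K(F)$ which is quasicentral for $\A$. The derivations $[y_t,\cdot]$ of $\A + \K(F)$ are uniformly bounded and converge pointwise in norm to $[y,\cdot]$. Hence their exponentials converge pointwise as well.
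\end{proof}

\begin{para}
Let $v$ be a tracial equivalence from $\phi$ to $\psi$ (Proposition \ref{prop:Tracial}). Say that countably generated closed right ideals $F_0 \subseteq E_\phi$ and $F_1 \subseteq E_\psi$ \emph{support} $v$ if they are invariant under $\phi(\A)$ and $\psi(\A)$ respectively, $vF_0 \subseteq F_1$, $v^*F_1 \subseteq F_0$, and
$$1-v^*v \in F_0, \qquad 1-vv^* \in F_1, \qquad v\phi(a) - \psi(a)v \in F_1 \cap F_0^* \quad (a \in \A).$$
By \ref{para:Leibniz}, any separable set of tracial equivalences has a common supporting pair, which can be chosen to contain given countable subsets of $E_\phi$ and $E_\psi$. For a supporting pair, $(F_0,F_1,v)$ is a cycle. We define
$$\Gamma(\phi,\psi) =_{df} [(F_0,F_1,v)] \in KK(X;\A,\D_\sigma).$$
\end{para}

\begin{lem} \label{lem:Gamma}
The class $\Gamma(\phi,\psi)$ does not depend on the choices, lies in $\ker(\ind)$, and is zero if $\phi$ and $\psi$ are weakly unitarily equivalent. Moreover, $\Gamma(\phi,\psi) + \Gamma(\psi,\sigma) = \Gamma(\phi,\sigma)$.
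\end{lem}

\begin{proof}
Two supporting pairs are contained in a third, so by (K3) the pair does not matter. By Proposition \ref{prop:Connected} (2), two choices of $v$ give operator homotopic cycles on a suitable pair. In ordinary KK theory, (K3) allows us to replace the cycle by $(\D,\D,v)$, whose index is $[1] - [1] = 0$. A unitary intertwiner is supported by $F_0 = F_1 = 0$.

Let $w$ be a tracial equivalence from $\psi$ to $\sigma$. Choose $F_0,F_1,F_2$ so that $(F_0,F_1)$ supports $v$ and $(F_1,F_2)$ supports $w$. Then $(F_0,F_2)$ supports $wv$. If $R_t$ is the rotation of $F_1 \oplus F_1$ through the angle $t \in [0,\pi/2]$, then $(1 \oplus w)R_t(v \oplus 1)$ joins $v \oplus w$ to the sum of $(F_0,F_2,wv)$ and a degenerate cycle.
\end{proof}

\begin{para}
To pass from weak unitary equivalence to unitary equivalence, we need a subgroup of $K_1(\D)$; compare \cite{LinUE} and \cite{GLN} Section 4. Let $F$ be a negligible module, and let $P \in \PP(F)$ be self-adjoint with $P^2 - P$ compact. Then $e^{2\pi iP} \in 1 + \K(F)$ has a class in $K_1(\D)$, computed from any inner product preserving embedding of $F$ in $\ell^2(\D)$. (Two such embeddings are joined by a rotation in $\ell^2(\D) \oplus \ell^2(\D)$.) Let $G_\sigma$ be the set of all these classes. The pairs $(F,P)$ are the odd cycles, so $G_\sigma$ is the range of the odd counterpart $KK^1(X;\A,\D_\sigma) \rightarrow K_1(\D)$ of $\ind$.
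\end{para}

\begin{lem} \label{lem:G}
For every $\phi \in H_\sigma$, $G_\sigma$ is the group of $K_1(\D)$-classes of unitaries in $\D \cap \phi(\A)'$.
\end{lem}

\begin{proof}
Given $(F,P)$, embed $F$ in $\D$ by Proposition \ref{prop:Embed}. Then $u = e^{2\pi iP} \in 1 + \K(F)$ becomes a unitary of $\D$. Lemma \ref{lem:DE} gives a bounded path of self-adjoint $y_t \in \K(F) \subseteq \D$ such that $ue^{-iy_t}$ asymptotically commutes with $\phi(\A)$. Applying a retraction gives a unitary $ue^{-iy} \in \D \cap \phi(\A)'$ with the same class as $u$.

Conversely, let $u \in \D \cap \phi(\A)'$ be a unitary. By Proposition \ref{prop:Connected} (1), $u_1 = e^{-iy}ue^{-iy'} \in 1 + \HH_\phi$ for some self-adjoint $y,y' \in \PP_\phi$. By \ref{para:Leibniz}, there is a countably generated $F \subseteq E_\phi$, invariant under $\phi(\A)$, $u$, $u^*$, $y$ and $y'$, such that $u_1 \in 1 + \K(F)$ and $y,y' \in \PP(F)$. Let $F^\infty = F \oplus F \oplus \cdots$. In $\PP(F^\infty)$, the unitary $u_1 \oplus 1$ is homotopic to $u \oplus 1$. The latter lies in the commutant of $\A$ on $F^\infty$, whose K theory vanishes by the infinite repeat argument. So $[u_1] \in K_1(\K(F^\infty))$ maps to zero in $K_1(\PP(F^\infty))$.

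By the six term sequence, $[u_1]$ is in the range of the exponential map. That is, $[u_1] = [e^{2\pi iP}]$, where $P$ is a self-adjoint lift of a projection in some $\M_n(\PP(F^\infty)/\K(F^\infty))$. Hence $[u] = [u_1] \in G_\sigma$.
\end{proof}

\begin{thm} \label{thm:Unital}
Let $\A$ be a unital separable nuclear C*-algebra, let $\B$ be a nonunital $\sigma$-unital $\Z$-stable C*-algebra, and let $\sigma : \A \rightarrow \C(\B)$ be a unital extension.

Then the map
$$\Gamma : \ee_\sigma(\A,\B) \rightarrow KK(X;\A,\C(\B)_\sigma) : [\phi] \mapsto \Gamma(\phi,\sigma)$$
has the following properties:
\begin{enumerate}
\item $\Gamma([\phi]) = \Gamma([\psi])$ if and only if $\phi$ and $\psi$ are weakly unitarily equivalent.
\item The range of $\Gamma$ is $\ker(\ind)$.
\item For $\phi \in H_\sigma$ and a unitary $u \in \C(\B)$, the extension $u\phi(\cdot)u^*$ is unitarily equivalent to $\phi$ if and only if $[u] \in G_\sigma + \pi_*K_1(\Mul(\B))$.
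\end{enumerate}
\end{thm}

\begin{proof}
(1) By Lemma \ref{lem:Gamma}, it suffices to show that $\Gamma(\phi,\psi) = 0$ implies weak unitary equivalence. Let $(F_0,F_1,v)$ be a cycle defining $\Gamma(\phi,\psi)$. By (K1), there is a negligible module $G$ such that, with $F_i' = F_i \oplus G$, the operator $v \oplus 1$ is operator homotopic to a unitary intertwiner $w : F_0' \rightarrow F_1'$. So $w^*(v \oplus 1)$ gives a unitary of $\PP(F_0')/\K(F_0')$ which is connected to $1$. Hence
$$(v \oplus 1) + c = wu \quad \text{on } F_0',$$
where $c \in \K(F_0',F_1')$, and $u$ is a finite product of unitaries $e^{iy}$ with $y = y^* \in \PP(F_0')$. By Lemma \ref{lem:DE}, there is a continuous path of unitaries $u_t \in 1 + \K(F_0')$ with $u_t^*au_t \rightarrow u^*au$ for all $a \in \A$.

Let $\vartheta$ be either $\phi$ or $\psi$, and embed $G$ in $\D$ by applying Proposition \ref{prop:Embed} to $\vartheta$. Then $F_0'$ and $F_1'$ are submodules of $\D^2$, on which $\A$ acts by $\phi' = \phi \oplus \vartheta$ and $\psi' = \psi \oplus \vartheta$ respectively. Also $V = (v \oplus 1) + c$ and $u_t$ become elements of $\M_2(\D)$. The element $1 - V^*V$ lies in $\K(F_0')$ and acts as zero on $F_0'$, so it is zero. Similarly $VV^* = 1$. The elements
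$$V^*\psi'(a)V - \phi'(a) \quad \text{and} \quad u_t^*\phi'(a)u_t - \phi'(a)$$
also lie in $\K(F_0')$, and they act on $F_0'$ as $u^*au - a$ and $u_t^*au_t - a$. Therefore $u_t^*\phi'(a)u_t \rightarrow V^*\psi'(a)V$ in $\M_2(\D)$. By (D3), $\phi'$ and $\psi'$ are conjugate by a unitary of $\M_2(\D)$.

It remains to cancel $\vartheta$. Let $\E = \M_2(\D) \cap (\phi \oplus \psi)(\A)'$, $p = 1 \oplus 0$ and $q = 0 \oplus 1$. The two choices of $\vartheta$ give $p \oplus p \sim q \oplus p$ and $p \oplus q \sim q \oplus q$ in $\M_2(\E)$. Since $p + q = 1$, both $p$ and $q$ are full in $\E$, and they have the same $K_0$ class. By (D2), $p \sim q$ in $\E$. The off-diagonal entry of a partial isometry implementing this is a unitary of $\D$ which conjugates $\phi$ to $\psi$.

(2) One inclusion is in Lemma \ref{lem:Gamma}. For the other, represent $\kappa \in \ker(\ind)$ by a Cuntz pair $(\theta_0,\theta_1)$ on $F = \ell^2(\D)$. Let $L = \D \oplus \ell^2(\D)$. We regard $\sigma$ as a map into $\K(L) = \D \otimes \K$, with $p = \sigma(1)$ the projection onto the first summand. Embed $\theta_1(1)F$ in the first summand by applying Proposition \ref{prop:Embed} to $\sigma$, and embed $(1-\theta_1(1))F$ in the second. Then $F \subseteq L$, and $\sigma$ restricts to $\theta_1$ on $F$. Moreover $zF = 0$, where $z \in \Z \subseteq p\K(L)p$ is as in that proposition.

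Put $\delta(a) = \theta_0(a) - \theta_1(a) \in \K(F) \subseteq \K(L)$. Since
$$\delta(ab) = \sigma(a)\delta(b) + \delta(a)\sigma(b) + \delta(a)\delta(b),$$
the map $\phi_0 = \sigma + \delta$ is a *-homomorphism, and it restricts to $\theta_0$ on $F$.

We check that $\tau \circ \phi_0 = \tau \circ \sigma$ for every $\tau$. Let $a \geq 0$. If $a \in \A_\tau$, then $\theta_i(a)\K(F) \subseteq \N_\tau$. So $\delta(a) \in \N_\tau$, and $\tau(\phi_0(a)) = \tau(\sigma(a))$. If $a \notin \A_\tau$, then $\tau(\sigma(a)) = \infty$. As $z$ commutes with $\phi_0(a)$, we have $\phi_0(a) \geq \phi_0(a)z = \sigma(a)z$. So $\tau(\phi_0(a)) = \infty$ by (Q3).

In particular, the projection $q = \phi_0(1)$ is full. By (K3), $[q] - [p] = \ind(\kappa) = 0$. By (D2), there is $s \in \D \otimes \K$ with $s^*s = p$ and $ss^* = q$. Then $\phi = s^*\phi_0(\cdot)s$ belongs to $H_\sigma$. For $v = ps \in \D$, we have
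$$v\phi(a) - \sigma(a)v = p\delta(a)s, \qquad 1 - v^*v = s^*\delta(1)s, \qquad 1 - vv^* = -p\delta(1)p .$$
So $v$ is a tracial equivalence from $\phi$ to $\sigma$, supported by $(s^*F,pF)$. The resulting cycle is isomorphic to $(qF,pF,pq)$, which is the compression of the Cuntz pair by the unit of $\A$. Hence $\Gamma([\phi]) = \kappa$.

(3) The two extensions are unitarily equivalent if and only if $u = \pi(U)u'$ for unitaries $U \in \Mul(\B)$ and $u' \in \D \cap \phi(\A)'$. By (D2), applied to $\D$ and to $\Mul(\B)$, a unitary of $\D$ lifts to a unitary if and only if its class is in $\pi_*K_1(\Mul(\B))$. Now use Lemma \ref{lem:G}.
\end{proof}

\section{Classifying extensions: The general case}

From here on, $\A$ and $\sigma$ need not be unital. The map $\phi \mapsto \phi^+$ identifies $\ee_\sigma(\A,\B)$ with $\ee_{\sigma^+}(\A^+,\B)$. Theorem \ref{thm:Unital} puts no condition on the unital extension, so it applies to $\sigma^+$ and gives our main result.

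\begin{thm} \label{thm:Main}
Let $\A$ be a separable nuclear C*-algebra, and let $\B$ be a nonunital $\sigma$-unital $\Z$-stable C*-algebra.

Then two extensions $\phi,\psi : \A \rightarrow \C(\B)$ are weakly unitarily equivalent if and only if $\tau \circ \phi^+ = \tau \circ \psi^+$ for all $\tau \in QT(\C(\B))$ and $\Gamma(\phi^+,\psi^+) = 0$.

Moreover, for every extension $\sigma$, the group
$$K_1(\C(\B)) \big/ \big(G_{\sigma^+} + \pi_*K_1(\Mul(\B))\big)$$
acts freely on $\ee_\sigma(\A,\B)$ by conjugation, and $[\phi] \mapsto \Gamma(\phi^+,\sigma^+)$ induces a bijection from the set of orbits onto
$$\ker\big( \ind : KK(Prim(\A^+);\A^+,\C(\B)_{\sigma^+}) \rightarrow K_0(\C(\B)) \big).$$
\end{thm}

\begin{para} \label{para:NowhereUnital}
The two corrections disappear under a mild condition. Call $\sigma$ \emph{nowhere unital} if $1 - \sigma(a)$ is full in $\D$ for every $a \in \A$. Every extension with large complement is nowhere unital. When $\D$ is simple, the condition just says that $\sigma$ is not unital. Put
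$$\J =_{df} \D \cap \bigcap \{\N_\tau : \tau(1) < \infty\}.$$

Suppose that $\sigma$ is nowhere unital. If $\tau(1) < \infty$, then $(\A^+)_\tau = \A^+$ and $\A_\tau = \A$. If $\tau(1) = \infty$, then $\|x\|_\tau = \infty$ for every full $x \in \D$, and so $(\A^+)_\tau = \A_\tau$. Thus negligible maps $\A \rightarrow \D$ have range in $\J$. A map $\A^+ \rightarrow \D$ is negligible if and only if it has range in $\J$ and is negligible on $\A$.
\end{para}

\begin{thm} \label{thm:NowhereUnital}
Let $\A$ and $\B$ be as in Theorem \ref{thm:Main}, and let $\sigma : \A \rightarrow \C(\B)$ be a nowhere unital extension.

Then restricting $\Gamma(\phi^+,\sigma^+)$ to $\A$ gives a bijection
$$\ee_\sigma(\A,\B) \rightarrow KK(X;\A,\C(\B)_\sigma).$$
\end{thm}

\begin{proof}
First consider the unital map $\iota : \mathbb{C} \rightarrow \D$. Its negligible modules are the countably generated modules with inner products in $\J$. Since $H_\iota = \{\iota\}$, Theorem \ref{thm:Unital} (2) shows that $\ind$ is injective on the KK group of $\iota$. Lemma \ref{lem:G} shows that $G_\iota = K_1(\D)$.

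Let $\chi : \A^+ \rightarrow \mathbb{C}$ be the character with kernel $\A$. By \ref{para:NowhereUnital}, $\chi$ turns negligible modules for $\iota$ into negligible modules for $\sigma^+$. Hence $G_{\sigma^+} = K_1(\D)$. By Theorem \ref{thm:Main}, it remains to prove that restriction
$$R : \ker(\ind) \rightarrow KK(X;\A,\D_\sigma)$$
is bijective.

For a Cuntz pair $(\theta_0,\theta_1)$ of $\A$, let $F$ be the closed span of $\theta_0(\A)\ell^2(\D)$ and $\theta_1(\A)\ell^2(\D)$. Its inner products lie in $\J$, and $\theta_0(a) - \theta_1(a) \in \K(F)$. So $(F,F,1)$, with the representations $\theta_0^+$ and $\theta_1^+$, is a cycle for $\sigma^+$ of index zero. The same construction applies to homotopies, and so defines a map $S : KK(X;\A,\D_\sigma) \rightarrow \ker(\ind)$. By (K3), $RS$ is the identity.

Now represent $\kappa \in \ker(\ind)$ by a Cuntz pair $(\theta_0,\theta_1)$ of $\A^+$. Put $p_i = \theta_i(1)$, and let $F'$ be the closed span of the ranges of $p_0$ and $p_1$. Its inner products lie in $\J$. By (K3), $SR(\kappa)$ is the class of $(F',F',1)$ with the representations $\theta_i + \chi(\cdot)(1-p_i)$. On $F'$, the identity is a compact perturbation of $p_1p_0 + (1-p_1)(1-p_0)$. So $SR(\kappa) = \kappa + \chi^*(\kappa')$, where $\kappa'$ is the class of the cycle $((1-p_0)F',(1-p_1)F',1-p_1)$ for $\iota$. Taking indices gives $\ind(\kappa') = 0$. Hence $\kappa' = 0$ and $SR(\kappa) = \kappa$.
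\end{proof}

For full extensions the action of $X$ is trivial. We get a version of \cite{NW1} Theorem 3.18 in which $\C(\B)$ need not be properly infinite. Below, $KK(\A,\J)$ is formed with countably generated Hilbert $\J$-modules.

\begin{cor} \label{cor:Full}
Let $\A$ and $\B$ be as in Theorem \ref{thm:Main}, and let $\sigma$ be an extension for which $\sigma^+$ is full.

Then the unitary equivalence classes of extensions $\phi$, such that $\phi^+$ is full and $\tau \circ \phi = \tau \circ \sigma$ for all bounded quasitraces $\tau$ of $\C(\B)$, are in bijection with $KK(\A,\J)$.
\end{cor}

\begin{proof}
If $\tau(1) = \infty$ and $\phi^+$ is full, then $\tau \circ \phi^+$ is infinite at every nonzero positive element. So the extensions in question are exactly those in $H_\sigma$, and a map into $\D$ is negligible if and only if its range is in $\J$. Passing to the submodule $F$ of the previous proof identifies $KK(X;\A,\D_\sigma)$ with $KK(\A,\J)$. As $\sigma$ is nowhere unital, Theorem \ref{thm:NowhereUnital} applies.
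\end{proof}

\begin{cor} \label{cor:PI}
Let $\A$ and $\B$ be as in Theorem \ref{thm:Main}, with $\C(\B)$ properly infinite. Let $\sigma$ be a nowhere unital, purely infinite extension.

Then $\C(\B)_\sigma(U) = Ideal(\sigma(\A(U)))$ for all open $U \subseteq X$. The set $H_\sigma$ consists of the purely infinite extensions $\phi$ with large complement such that $Ideal(\phi(a)) = Ideal(\sigma(a))$ for all $a \in \A$. The map
$$\ee_\sigma(\A,\B) \rightarrow KK(X;\A,\C(\B)_\sigma) : [\phi] \mapsto [\phi]_{KK(X)}$$
is a bijection.
\end{cor}

\begin{proof}
By (Q2), an extension $\phi$ is purely infinite if and only if every $\tau \circ \phi$ takes only the values $0$ and $\infty$. In that case, $\tau \circ \phi$ is determined by $\phi^{-1}(\N_\tau)$. In particular $\A_\tau = \sigma^{-1}(\N_\tau)$, which gives the first statement. Since $\D$ is properly infinite, every nonzero quasitrace is infinite at every full positive element. So $\phi \in H_\sigma$ if and only if $\phi$ is purely infinite, is nowhere unital, and generates the same ideals as $\sigma$.

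For such $\phi$, the maps $\phi^+$ and $\sigma^+$ are themselves negligible. So $v = 0$ is a tracial equivalence supported by $(\D,\D)$. Hence the bijection of Theorem \ref{thm:NowhereUnital} is $[\phi] \mapsto [\phi]_{KK(X)} - [\sigma]_{KK(X)}$. Finally, let $s \in \D$ be an isometry with $1 \preceq 1 - ss^*$. Then $s\phi(\cdot)s^*$ has large complement, lies in $H_\sigma$, and has the same KK class as $\phi$. So it is unitarily equivalent to $\phi$, and $\phi$ has large complement.
\end{proof}

\begin{para}
When $\C(\B)$ is properly infinite, every full extension is purely infinite by (Q2). Strongly $O_\infty$-stable extensions, and extensions into a purely infinite corona algebra, are purely infinite too. The action of $Prim(\C(\B))$ used in \cite{NW1} and \cite{NW2} has the same equivariant maps as the action in Corollary \ref{cor:PI}, namely those with $\rho(a) \in Ideal(\sigma(a))$ for all $a$, so it gives the same KK group. Thus, for $\Z$-stable $\B$, Corollary \ref{cor:PI} contains \cite{NW1} Theorems 3.18 and 4.15 and \cite{NW2} Theorem 3.7.

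Two questions are not settled here. The last two of these theorems also apply to some ideals that are not $\Z$-stable, and we do not know whether Theorem \ref{thm:Main} holds for all pure $\B$. Also, as in \cite{NW1} and \cite{NW2}, the classification starts from a given extension $\sigma$. We have not determined which families of traces on $\A^+$ have the form $(\tau \circ \sigma^+)_\tau$.
\end{para}

\end{document}
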